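# Fermi acceleration for Sinai billiards with moving scatterers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle in a planar dispersing billiard with finite horizon whose scatterers move and deform periodically in time. Unless the table is merely translated, the energy tends to infinity for a set of initial conditions whose density tends to one at high speed. Almost every such orbit gains speed linearly in time, up to logarithms, and the rescaled adiabatic invariant converges to a squared Bessel process. This proves the Loskutov–Ryabov–Akinshin conjecture for these billiards. The proof combines standard pairs with Fourier estimates for the frozen dynamics.

## 1. Introduction

This paper concerns a particle that collides elastically with periodically moving convex obstacles. Fermi [F] proposed collisions with moving obstacles as a source of cosmic rays, and the basic question is whether the energy tends to infinity. In one dimension, with a smoothly moving wall, KAM curves prevent this [LL]. Even the chaotic, piecewise smooth models of [DD] are recurrent. In two dimensions, Loskutov, Ryabov and Akinshin [LRA] conjectured that acceleration occurs when the static billiard is chaotic, the Lorentz gas being their main example. Heuristic arguments predict a diffusion of the energy [J], an exponential distribution of velocities [JS], and quadratic growth of the mean energy [GRT]. See [Le] for a recent account.

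Much less has been proved. Gelfreich and Turaev [GT] construct accelerating orbits by shadowing hyperbolic orbits of the frozen tables, which gives no information on their measure. Zhou [Z] obtains acceleration on a large set for a rectangle with moving slits, by means of a resonance. For dispersing tables, Stenlund, Young and Zhang [SYZ] prove loss of memory when the scatterers are displaced between collisions, so that the speed never changes. The closest results are those of Chernov and Dolgopyat on a heavy disk [CD1] and on the Galton board [CD2]; in both models the total energy is conserved. As far as we know, acceleration on a set of positive measure had not been established for any Sinai billiard with periodically moving scatterers. We prove it, under the finite horizon condition, for every smooth periodic motion other than a rigid translation of the table, and we obtain the predicted limit law.

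At speed $R$ the collision map is a fully coupled fast-slow system with singularities. The adiabatic invariant takes steps of order one and has a drift of order $1/R$. Whether it escapes depends on the exact ratio of drift to variance. The difficulty is that comparison with a frozen billiard produces an error which is already larger than the drift.

We use the idea by which De Simoi and Liverani [DL] prove a local limit theorem for fast-slow expanding maps. Standard pairs [D2, CD1] split the evolution into blocks, each block is shadowed by a simpler dynamics, and the slow variable is then resolved below the size of a single step by iterating standard pairs with complex weights. Here the relevant slow variable is the phase of the forcing. We show that the unknown drift is essentially Lipschitz on the scale of one free flight. The Fourier estimate then makes its average independent of the past, and the invariance of the Liouville measure determines its value. This last step is the rigorous form of a familiar physical argument, see [J]. The billiard estimates are short because we parametrize wave fronts by direction. In this parameter the inverse branches are smooth even at grazing collisions, so densities of bounded variation can replace homogeneity strips.

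The results are stated in Section 2. Section 3 constructs standard pairs and Section 4 contains the first order averaging estimates. In Section 5 we derive the theorems from an estimate for one block, which is proved in Sections 6 and 7. Appendix A contains the Fourier estimate and Appendix B proves that the variance is positive.

**Notation.** As in [DL], $C_\#$ and $c_\#$ denote positive constants that depend only on the moving table and may change at each occurrence. We write $\mathcal O(X)$ for a quantity bounded by $C_\#X$, and $\mathcal O(R^{-\infty})$ for one that decays faster than every power of $R$. An event is *overwhelming* if its complement has probability $\mathcal O(R^{-\infty})$. We set $\mathbf e(\alpha)=(\cos\alpha,\sin\alpha)$ and $\mathbf e^\perp=\mathbf e'$.

## 2. The system and the results

Let $O_i(t)\subset\mathbb R^2$ be finitely many compact convex sets. We assume that their support functions $h_i(\theta,t)$ are $C^\infty$, are $1$-periodic in $t$, and satisfy $h_i+\partial_\theta^2h_i>0$. The translates $O_i(t)+\mathbf m$, $\mathbf m\in\mathbb Z^2$, are the *scatterers*. We assume:

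**(A1)** For each $t$ the scatterers are pairwise disjoint, and every straight line meets the interior of one of them.

**(A2)** There is no curve $\mathbf c(t)$ such that $O_i(t)=O_i(0)+\mathbf c(t)$ for all $i$ and $t$.

Let $Q_t\subset\mathbb T^2$ be the complement of the scatterers. The particle moves freely in $Q_t$. At a boundary point with outward normal $n=\mathbf e(\theta)$ the scatterer has normal velocity $\dot h=\partial_th_i(\theta,t)$, and the reflection law is
$$v^+=v^-+2(\dot h-v^-\cdot n)\,n. \tag{2.1}$$

### 2.1. The adiabatic invariant

Set $w(t)=|Q_t|^{1/2}$ and $I(t)=w(t)|v(t)|$. Let $T_t$ be the collision map of the static table $Q_t$ and let $\mu_t$ be its smooth invariant probability. Denote by $\varphi$ the angle of reflection and by $\mathsf l$ the length of a free flight.

At high speed, one flight and one collision change $I$ by approximately $2w\dot h\cos\varphi+\dot w\,\mathsf l$. This function has zero mean, because
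$$\mu_t(\mathsf l)=\frac{\pi|Q_t|}{|\partial Q_t|},\qquad \mu_t(2\dot h\cos\varphi)=-\frac{\pi\,\partial_t|Q_t|}{2|\partial Q_t|}.$$
Let $\sigma^2(t)$ be its asymptotic (Green–Kubo) variance under $T_t$, and define
$$\bar\tau(t)=w(t)\mu_t(\mathsf l),\qquad \mathsf n=\int_0^1\frac{dt}{\bar\tau(t)},\qquad D=\frac12\int_0^1\frac{\sigma^2(t)}{\bar\tau(t)}\,dt,\qquad \mathsf v=\frac{2D}{\mathsf n}. \tag{2.2}$$

**Proposition 2.1.** *Under (A1), $D>0$ if and only if (A2) holds.*

The proof is in Appendix B.

### 2.2. Fermi acceleration

Let $\mathcal E\subset Q_0\times\mathbb R^2$ be the set of initial conditions whose orbit has only transversal collisions, finitely many in each bounded time interval, and satisfies $|v(t)|\to\infty$ as $t\to\infty$.

**Theorem 2.2 (Fermi acceleration).** *Assume (A1) and (A2).*

(a) *For each $\gamma\in(0,1)$ there is $C_\gamma$ such that, for all $R\ge1$, the proportion of initial conditions with $R\le|v|\le2R$ that do not belong to $\mathcal E$ is at most $C_\gamma R^{-\gamma}$.*

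(b) *For Lebesgue almost every point of $\mathcal E$ and all large $t$,*
$$t(\log t)^{-7}\le|v(t)|\le t(\log t)^3 .$$

In particular $\mathcal E$ has infinite measure. Since collisions occur at a rate comparable to $|v|$, the speed after $n$ collisions is $n^{1/2+o(1)}$ almost everywhere on $\mathcal E$.

### 2.3. The limit law

**Theorem 2.3.** *Assume (A1) and (A2). Let the initial condition have an absolutely continuous law carried by $\mathcal E$. As $\Theta\to\infty$, the process $u\mapsto I(\Theta u)/\Theta$ converges in law, uniformly on bounded intervals, to $\frac D2|\mathbf B_u|^2$, where $\mathbf B$ is a standard Brownian motion in $\mathbb R^4$ started at the origin. In particular, the limit law of $I(t)/(Dt)$ is $xe^{-x}dx$.*

This is the law of the speed for the exponential velocity distribution predicted in [JS].

**Remark 2.4.** We make no claim about rigid translations, for which $D=0$, or about tables with infinite horizon or focusing boundary.

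## 3. Standard pairs and families

### 3.1. The collision map

By (A1) and compactness, there is $r>0$ such that distinct scatterers are always at distance at least $10r$, and the free flights of a fast particle have bounded length.

A *ray* is a uniform motion $q(t)=p\,\mathbf e^\perp(\alpha)+V(t-s)\mathbf e(\alpha)$. We set
$$I=w(s)V,\qquad \varepsilon=1/I,\qquad y=(s,\varepsilon),$$
and always take $0\le\varepsilon\le\varepsilon_0$ with $\varepsilon_0$ small. The value $\varepsilon=0$ describes an oriented line in the table frozen at time $s$. Near the origin this $I$ differs from $I(t)$ by $\mathcal O(1)$. The Liouville measure $dq\,dv$ becomes
$$m=w(s)^{-3}I^2\,d\alpha\,dp\,ds\,dI. \tag{3.1}$$

A *state* is a tuple $(i,\alpha,p,y)$ whose line passes within distance $r$ of $O_i(s)$. The map $F$ follows the ray from there to the first scatterer $O_j+\mathbf m\ne O_i$, reflects it, and translates the result by $-\mathbf m$. We call $(i,j,\mathbf m)$ the *label* of the collision. There are finitely many labels.

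A state is *physical* if its ray meets the moving $O_i$. On physical states $F$ is the collision map. It is invertible away from grazing collisions, and it preserves $m$. Indeed, if $\mathsf R$ is the reflection in the tangent line, variations at fixed time satisfy $\delta q^+=\mathsf R\delta q^-$, while $\delta v^+-\mathsf R\delta v^-$ depends only on $\delta q^-$. For $\varepsilon=0$ we recover $T_s$, and $\mu_s$ is the normalized measure $d\alpha\,dp$ on physical states.

**Lemma 3.1.** *For each label there are smooth functions $A,B,\tau,a$ of $(\alpha,\beta,y)$ with the following properties. The ray $(\alpha,p,y)$ meets $O_j+\mathbf m$ if and only if $p=A(\alpha,\beta,y)$ for some $\beta\in[\alpha,\alpha+2\pi]$. On this interval $-\partial_\beta A$ is comparable to $\sin\frac{\beta-\alpha}2$. The reflected and translated ray has direction $\beta$ and*
$$p_1=B,\qquad s_1=s+\varepsilon\tau,\qquad \varepsilon_1=\frac{\varepsilon}{1+\varepsilon a},\quad\text{that is, } I_1=I+a. \tag{3.2}$$

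*Proof.* Let $c(\theta,t)$ be the point of the scatterer with normal $n=\mathbf e(\theta)$, and put $\nu=1/V=\varepsilon w(s)$. For fixed $(\alpha,y)$, the equation $t=s+\nu\,c(\theta,t)\cdot\mathbf e(\alpha)$ determines $t$ as a smooth function of $\theta$. The resulting curve $\theta\mapsto c$ is $\mathcal O(\varepsilon)$-close to the frozen boundary in every $C^k$ norm, hence strictly convex. A ray meets the moving scatterer exactly when its line meets this curve.

Rays enter through the arc on which $\omega:=\nu\dot h-\mathbf e(\alpha)\cdot n\ge0$. On this arc $p=c\cdot\mathbf e^\perp(\alpha)$ decreases, and its derivative has simple zeros at the two ends. By (2.1),
$$\beta=\arg(\mathbf e(\alpha)+2\omega n)=2\theta-\alpha-\pi+\mathcal O(\varepsilon),\qquad \nu_1=\nu(1+4\nu\omega\dot h)^{-1/2}.$$
So $\beta$ can replace $\theta$ as a variable. At the ends $\omega=0$, hence $\beta=\alpha$ and $\beta=\alpha+2\pi$ there. Finally $p_1=(c-\mathbf m)\cdot\mathbf e^\perp(\beta)$ and $s_1=t-\nu_1(c-\mathbf m)\cdot\mathbf e(\beta)$. Both $s_1-s$ and $I_1/I-1$ are smooth and vanish at $\varepsilon=0$, which defines $\tau$ and $a$. ∎

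For $\varepsilon=0$ we have $\omega=\sin\frac{\beta-\alpha}2=\cos\varphi$. Put
$$S(\alpha,\beta)=c\cdot\mathbf e(\alpha)-(c-\mathbf m)\cdot\mathbf e(\beta),\qquad \kappa=\tfrac12(h+\partial_\theta^2h)\,\omega .$$
Generating functions of this kind are used for convex billiards in [BM]. Direct differentiation gives, at $\varepsilon=0$,
$$A=\partial_\alpha S,\qquad B=-\partial_\beta S,\qquad \tau=wS,\qquad a=2w\dot h\,\omega+\dot wS, \tag{3.3}$$
$$\partial_\alpha A=-\kappa-c\cdot\mathbf e(\alpha),\qquad \partial_\alpha B=-\partial_\beta A=\kappa,\qquad \partial_\beta B=\kappa-(c-\mathbf m)\cdot\mathbf e(\beta). \tag{3.4}$$
Fix $\frac12<\lambda_0<\lambda<1$ such that $\lambda_0\ge(\kappa+r)/(\kappa+6r)$ for all collisions.

An *observable* is a function of the label and of $(\alpha,\beta,y)$ which is Lipschitz for each label and $1$-periodic in $s$. We view it as a function of the state before the collision. We write $\|g\|$ for its Lipschitz norm and $\bar g(s)$ for its $\mu_s$-average at $y=(s,0)$. The function $S$ is cohomologous to $\mathsf l$. Hence $\bar\tau$ agrees with (2.2), $\bar a=0$, and $a$ has asymptotic variance $\sigma^2(s)$.

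### 3.2. Standard pairs: definition and invariance

We choose $C_1,C_2,C_3$ large, then $\delta$ small, then $\varepsilon_0$ small. A *standard curve* $W$ is a $C^2$ family of states $(i,\alpha,P(\alpha),y(\alpha))$, with $\alpha$ in an interval $J$ of length at most $\delta$, such that:

**(S1)** each line of $W$ contains a point $q$ with $\operatorname{dist}(q,O_i(s))\le r$ and $P'+q\cdot\mathbf e(\alpha)\ge-r$;

**(S2)** $|P'|\le C_1$, $|s'|\le C_1\varepsilon$, $|\varepsilon'|\le C_1\varepsilon^2$, $|P''|\le C_2$, $|s''|\le C_3\varepsilon$ and $|\varepsilon''|\le C_3\varepsilon^2$.

Here $P'+q\cdot\mathbf e(\alpha)$ is the radius of curvature of the wave front at $q$. The curve is *interior* if (S1) holds with $r/4$ and (S2) holds with the constants $\lambda C_k$. It is *frozen* if $\varepsilon\equiv0$. Its *level* is the value of $I$ at the midpoint of $J$.

A *standard pair* $\ell=(W,\rho)$ consists of a standard curve and a function $\rho\ge0$ of bounded variation that vanishes outside $J$. It defines the measure $\rho\,d\alpha$ on $W$. The variation $\operatorname{Var}\rho$ is taken on $\mathbb R$, so it bounds $\|\rho\|_\infty$ and $\|\rho\|_1$, and it does not increase when $\rho$ is restricted to an interval. A *standard family* is a sum of standard pairs. Its mass and variation are the sums of those of its members.

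**Proposition 3.2 (Invariance).** *If $\ell$ is a standard pair, then $F_*\ell$ is a finite family of interior pairs with variation at most $\lambda\operatorname{Var}\rho+C_\#\|\rho\|_1$.*

*Proof.* Put $E(\alpha,\beta)=P(\alpha)-A(\alpha,\beta,y(\alpha))$. Suppose that a ray of $W$ meets a scatterer ahead of $O_i$ at the point $c$, with outgoing angle $\beta$. By (S1), $P'+c\cdot\mathbf e(\alpha)\ge7r$. Evaluate $\kappa$ at this collision. Since $\delta$ and $\varepsilon_0$ are small, (3.4) gives, on all of $J\times\{\beta\}$,
$$\partial_\alpha E\ge\kappa+6r,\qquad |\partial_\beta E|\le\kappa+r,\qquad \Big|\frac d{d\alpha}B(\alpha,\beta,y(\alpha))\Big|\le\kappa+r. \tag{3.5}$$

A ray meets a given scatterer if and only if $E(\alpha,\alpha)\le0\le E(\alpha,\alpha+2\pi)$. At most one of these two functions comes close to zero on $J$, and then its derivative is at least $4r$. So these rays form an initial or a final segment of $J$, possibly empty or all of $J$. The scatterers met by the thin beam $W$ are linearly ordered along it. Therefore the rays that hit a given scatterer $O$ first form an interval $J_O$.

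On $J_O$ the equation $E=0$ defines a decreasing inverse branch $\alpha=\eta(\beta)$, with $|\eta'|=|\partial_\beta E|/\partial_\alpha E\le\lambda_0$. The image curve has $P_1(\beta)=B(\eta,\beta,y\circ\eta)$, and its density is $|\eta'|\,\rho\circ\eta$. By (3.4),
$$P_1'+(c-\mathbf m)\cdot\mathbf e(\beta)=\kappa(1+\eta')+\mathcal O(\varepsilon).$$
This gives (S1) with $r/4$, and a bound on $P_1'$ independent of $C_1$. Differentiating (3.2) gives $|s_1'|\le\lambda_0|s'|+\mathcal O(\varepsilon)$. A second differentiation gives
$$\eta''=-\frac{P''\eta'^2}{\partial_\alpha E}+\mathcal O(1),\qquad |P_1''|\le\lambda_0|P''|+\mathcal O(1),\qquad |s_1''|\le\lambda_0|s''|+\mathcal O(C_1C_2\varepsilon).$$
The inequalities for $\varepsilon_1$ are those for $s_1$, with $\varepsilon^2$ in place of $\varepsilon$. For small $\varepsilon_0$ the implied constants do not depend on the $C_k$. A successive choice of $C_1,C_2,C_3$ therefore gives (S2) with the constants $\lambda C_k$.

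It remains to bound the variation. By Lemma 3.1, $|\eta'|$ is comparable to $\sin\frac{\beta-\eta(\beta)}2$, so every image has length $\mathcal O(\sqrt\delta)$. Each scatterer with $J_O\ne\emptyset$, except the farthest, is grazed by a ray of $W$, so its branch has $|\eta'|=\mathcal O(\sqrt\delta)$. Hence, if $\rho$ is the indicator of an interval, the images have variation at most
$$\sum_O\big(2\sup|\eta'|+C_\#\sqrt\delta\big)\le2\lambda_0+C_\#\sqrt\delta\le\lambda\operatorname{Var}\rho .$$
By the coarea formula the same bound holds for every $\rho\ge0$. Finally, divide each image longer than $\delta$ into intervals of length between $\delta/4$ and $\delta/2$. In each of them, cut at a point where the density does not exceed its mean. This adds at most $C_\#\|\rho\|_1$ to the variation. ∎

For a pair of mass one we write $\mathbb E$ for integration against $\ell$, and $\alpha_n,s_n,I_n$ for the coordinates after $n$ collisions. Iterating the proposition gives increasing partitions $\mathcal F_n$ of $J$. Conditioned on $\mathcal F_n$, the state at time $n$ is distributed according to a normalized standard pair $\ell_n$. If $Z_n$ is the variation of $\ell_n$, then
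$$\mathbb E(Z_{n+k}\mid\mathcal F_n)\le\lambda^kZ_n+C_\#. \tag{3.6}$$
Pieces that leave $\{\varepsilon\le\varepsilon_0\}$ are discarded. On an atom of $\mathcal F_{n+k}$, the quantities $\alpha_n$, $I_n$ and $s_n$ oscillate by $\mathcal O(\lambda^k)$.

**Remark 3.3.** For fixed $y$, the physical states form bands bounded by smooth graphs over $\alpha$. Slicing them by lines of slope $C_1/2$ shows that $m$ and $\mu_s$ are mixtures of normalized interior pairs of variation $\mathcal O(1)$.

### 3.3. Matching nearby pairs

Two standard pairs are *$(d,\varsigma)$-close* if they have the same $i$, $J$ and $\rho$, and if $\|P-\tilde P\|_{C^1}\le d$ and $\|y-\tilde y\|_{C^1}\le\varsigma$. The next result replaces the shadowing lemmata of [DL]. Its $L^1$ estimate is of the type used for interval maps in [K].

**Proposition 3.4 (Matching).** *Let $\ell,\tilde\ell$ be $(d,\varsigma)$-close and contained in $\{\varepsilon\le2/R\}$, with $R$ large. Let $1\le n\le\sqrt R$ and $\varsigma_*=n\varsigma+d/R$. Then*
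$$F^n_*\ell=\sum_j\ell_j+\mathfrak U,\qquad F^n_*\tilde\ell=\sum_j\tilde\ell_j+\tilde{\mathfrak U},$$
*where all four standard families have variation $\mathcal O(\operatorname{Var}\rho)$, and:*

(a) *$\mathfrak U$ and $\tilde{\mathfrak U}$ have mass $\mathcal O\big((d+n^2\varsigma)\operatorname{Var}\rho\big)$;*

(b) *$\ell_j$ and $\tilde\ell_j$ are $\big(C_\#(\lambda^nd+\varsigma_*),C_\#\varsigma_*\big)$-close;*

(c) *two orbits that end on $\ell_j$ and $\tilde\ell_j$ at the same angle have the same labels, and for $k\le n$*
$$|\alpha_k-\tilde\alpha_k|\le C_\#(\lambda^kd+\varsigma_*),\qquad |y_k-\tilde y_k|\le C_\#\varsigma_*.$$

*If both pairs are frozen at the same time, this holds for all $n$ with $\varsigma=\varsigma_*=0$, and in (c) one may replace $d$ by $\|P-\tilde P\|_\infty$.*

*Proof.* We may assume that $d+n^2\varsigma$ is small, since otherwise nothing needs to be matched. Consider one collision. By the previous proof, $J_O$ and $\tilde J_O$ differ by a set of measure $\mathcal O(d+\varsigma)$. Let $J'$ be the intersection of the domains of $\eta$ and $\tilde\eta$. It is an interval. Since $|E-\tilde E|\le\|P-\tilde P\|_\infty+C_\#\varsigma$, (3.5) and the formula for $\eta'$ give
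$$\|\eta-\tilde\eta\|_{C^1(J')}=\mathcal O(d+\varsigma).$$

Suppose that $\eta(\beta)\in J_O\cap\tilde J_O$ is farther than $C_\#(d+\varsigma)$ from the ends of this interval, and that $\beta-\eta(\beta)$ is equally far from $0$ and $2\pi$. Then $\tilde E(\cdot,\beta)$ has a nearby zero which describes a collision, so $\beta\in J'$. Thus restricting the images to $J'$ loses mass $\mathcal O((d+\varsigma)\operatorname{Var}\rho)$. Moreover
$$\int_{J'}\big|\,|\eta'|\rho\circ\eta-|\tilde\eta'|\rho\circ\tilde\eta\,\big|\le C_\#(d+\varsigma)\operatorname{Var}\rho. \tag{3.7}$$
This is immediate for the indicator of an interval, and the coarea formula gives the general case.

Subtract the formulas for the two image curves. Using (3.2), (3.5) and (S2), we obtain on $J'$
$$\begin{aligned}
\|P_1-\tilde P_1\|_\infty&\le\lambda_0\|P-\tilde P\|_\infty+C_\#\varsigma,\\
\|P_1'-\tilde P_1'\|_\infty&\le\lambda_0\|P'-\tilde P'\|_\infty+C_\#(\|P-\tilde P\|_\infty+\varsigma),\\
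\|s_1-\tilde s_1\|_{C^1}&\le\|s-\tilde s\|_{C^1}+C_\#\|\varepsilon-\tilde\varepsilon\|_{C^1}+C_\#(d+\varsigma)/R,\\
\|\varepsilon_1-\tilde\varepsilon_1\|_{C^1}&\le(1+C_\#/R)\|\varepsilon-\tilde\varepsilon\|_{C^1}+C_\#(d+\varsigma)/R^2 .
\end{aligned}$$
After $k$ steps, let $d_k=\|P-\tilde P\|_{C^1}$ and $x_k=\|s-\tilde s\|_{C^1}+n\|\varepsilon-\tilde\varepsilon\|_{C^1}$. Then
$$d_k\le C_\#\lambda^kd+C_\#\max_{l<k}x_l,\qquad x_{k+1}\le(1+C_\#/n)x_k+C_\#d_k/R .$$
Hence $x_k=\mathcal O(\varsigma_*)$ for $k\le n$, which is (b). Item (c) follows by backward induction from $\alpha_n=\tilde\alpha_n$, because $|\eta'|\le\lambda_0$. For pairs frozen at the same time $x_k=0$, and (c) uses only the first of the four inequalities.

We iterate this construction, keeping on each matched curve its own pushed forward density. We make the artificial cuts at common points, chosen using the sum of the two densities. As in Proposition 3.2, the retained and the discarded families have variation $\mathcal O(\operatorname{Var}\rho)$. At step $k$ the discarded mass grows by $\mathcal O((d_k+x_k)\operatorname{Var}\rho)$. By (3.7), so does the $L^1$ distance between the retained densities. At the last step we keep the minimum of the two densities and discard the excess. This proves (a). ∎

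In particular, for every observable $g$,
$$|\ell(g\circ F^{n-1})-\tilde\ell(g\circ F^{n-1})|\le C_\#(d+n^2\varsigma)\|g\|\operatorname{Var}\rho. \tag{3.8}$$

**Remark 3.5.** Let $\ell$ be an interior pair in $\{\varepsilon\le2/R\}$. Translate it by a vector of small length $d$ in the variables $(\alpha,p,Rs)$. The result is a standard pair. Replacing both densities by their minimum removes from each pair a mass at most $d\operatorname{Var}\rho$, of variation $\mathcal O(\operatorname{Var}\rho)$. The remaining pairs are $(C_\#d,C_\#d/R)$-close.

## 4. Averaging

### 4.1. The frozen dynamics

The only statistical result about billiards that we quote is exponential mixing of the collision map. For functions $f,g$ that are Lipschitz in the collision point and the angle of reflection,
$$|\mu_s(f\cdot g\circ T_s^n)-\mu_s(f)\mu_s(g)|\le C_\#e^{-c_\#n}\|f\|_{\rm Lip}\|g\|_{\rm Lip}. \tag{4.1}$$
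For one table this is due to Young [Y]. The constants are uniform in $s$ by compactness, since the spectral gap is stable under movements and deformations of the scatterers [DZ].

The collision point and the angle are smoothly equivalent to $(\alpha,\beta)$. The label changes only across finitely many curves of bounded length, on which the incoming line is tangent to a scatterer. Smoothing near these curves shows that (4.1) holds, with other constants, for functions that are Lipschitz away from them. In particular it holds for observables.

**Lemma 4.1.** *For every standard pair frozen at time $s$ and every observable $g$,*
$$\big|\ell(g\circ T_s^n)-\bar g(s)\|\rho\|_1\big|\le C_\#e^{-c_\#n}\|g\|\operatorname{Var}\rho .$$

*Proof.* After one step we may assume that $\ell$ is interior. Average its translates in $(\alpha,p)$ against a smooth kernel of width $d$. By Remark 3.5 and (3.8), this changes $\ell(g\circ T_s^n)$ by $\mathcal O(d\|g\|\operatorname{Var}\rho)$. The averaged measure has a density of $C^1$ norm $\mathcal O(d^{-3}\|\rho\|_1)$. At the next collision it becomes a density with respect to $\mu_s$ that is Lipschitz away from the curves above. Apply (4.1) and choose $d$ exponentially small in $n$, at a sufficiently slow rate. ∎

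### 4.2. Deviations from the average

Given a large $R$, we set
$$K=4\lceil\log^2R\rceil,\qquad N=\lceil R^{1/3}\rceil,\qquad M=\lceil R^{3/2}\rceil .$$
When we study a block of $M$ collisions, we replace $I_1=I+a$ in (3.2) by $I_1=I+\chi(I/R)a$. Here $\chi$ is a fixed smooth function, supported in $[0.6,1.4]$ and equal to $1$ on $[0.8,1.2]$. This makes $\{R/2\le I\le2R\}$ invariant. Propositions 3.2 and 3.4 remain valid, since they use only that the derivatives of $\varepsilon_1-\varepsilon$ of order $j$ in $\varepsilon$ are $\mathcal O(\varepsilon^{2-j})$.

**Lemma 4.2.** *Let $\bar g=0$, let $\ell$ lie in $\{R/2\le I\le2R\}$, and let $n\ge K/2$. Then*
$$|\ell(g\circ F^n)|\le C_\#K^2R^{-1}\|g\|\big(\|\rho\|_1+\mathcal O(R^{-\infty})\operatorname{Var}\rho\big).$$

*Proof.* After $n-K/4$ steps the variation is at most $\lambda^{K/4}\operatorname{Var}\rho+C_\#\|\rho\|_1$. Each resulting pair is $(0,C_\#/R)$-close to a frozen one. Apply (3.8) and Lemma 4.1 to the remaining $K/4$ steps. ∎

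We call a normalized pair *$R$-admissible* if it has level $L\in[0.9R,1.1R]$ and variation at most $R^{10}$. Define
$$G_1=R\,a\circ F^K,\qquad G_2=a^2+2\sum_{0<j<2K}a\cdot a\circ F^j. \tag{4.2}$$

**Lemma 4.3.** *For an $R$-admissible pair, with overwhelming probability,*
$$\max_{n\le M}|I_n-L|\le2K^2R^{3/4},\qquad s_M-s_0=\frac M{\mathsf nL}\big(1+\mathcal O(R^{-1/5})\big). \tag{4.3}$$
*On this event the cutoff has no effect. Moreover,*
$$\mathbb E(I_M-I_0)=\frac1R\sum_{n<M}\mathbb E(G_1\circ F^n)+\mathcal O(K),\qquad \mathbb E(I_M-I_0)^2=\sum_{n<M}\mathbb E(G_2\circ F^n)+\mathcal O(MR^{-1/5}). \tag{4.4}$$

*Proof.* Let $g$ be $a$ or $\tau/\bar\tau(s)-1$, and put $g_n=g\circ F^n$. For $K\le n<M$ set
$$X_n=\mathbb E(g_n\mid\mathcal F_{n+K})-\mathbb E(g_n\mid\mathcal F_{n-K}).$$
The first term is $g_n+\mathcal O(\lambda^K)$. By Lemma 4.2, (3.6) and Markov's inequality, the second term is $\mathcal O(K^2/R)$ for all these $n$, with overwhelming probability.

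Along each residue class modulo $2K$ the $X_n$ are bounded martingale differences. Azuma's inequality therefore gives, with overwhelming probability,
$$\max_{n\le M}\Big|\sum_{k<n}g_k\Big|\le K^2R^{3/4}.$$
For $g=a$ this is the first part of (4.3). For the second part, note that
$$\mathsf n(s_M-s_0)+\mathcal O(1)=\int_{s_0}^{s_M}\frac{ds}{\bar\tau}=\sum_{k<M}\Big(\frac{\varepsilon_k\,\tau\circ F^k}{\bar\tau(s_k)}+\mathcal O(R^{-2})\Big),$$
and that $\varepsilon_k=L^{-1}(1+\mathcal O(R^{-1/5}))$.

The first formula in (4.4) is a shift of the summation index. For the second, take $g=a$. In $L^2$, the sum $\sum X_n$ has norm $\mathcal O(KR^{3/4})$ and differs from $I_M-I_0$ by $\mathcal O(K^2R^{1/2})$. Also $\mathbb E(X_nX_{n+j})$ vanishes for $j\ge2K$ and equals $\mathbb E(g_ng_{n+j})+\mathcal O(K^2/R)$ for $0\le j<2K$. ∎

## 5. Combining many blocks: proof of the main results

Lemma 4.2 bounds the drift only up to a factor $K^2$. The following sharper statement is proved in Section 7.

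**Proposition 5.1 (One block estimate).** *For an $R$-admissible pair of level $R$,*
$$\mathbb E(I_M-I_0)=\frac MR\big(\mathsf v+\mathcal O(R^{-1/50})\big),\qquad \mathbb E(I_M-I_0)^2=M\big(\mathsf v+\mathcal O(R^{-1/50})\big).$$

We first deduce the theorems from it, by the Lyapunov function method of Lamperti [La]. Fix a large $R_*$. A normalized pair of level $R$ is *good* if $R\ge R_*$ and its variation is at most $R^{10}$.

Starting from a good pair, we run one block of $M$ collisions, pass to the conditional pair, and repeat with the new level. A block *fails* if (4.3), with doubled constants, is violated on the atom reached, or if the variation of the new pair exceeds the tenth power of its level. By Lemma 4.3 and (3.6), this has probability $\mathcal O(R^{-10})$. After a failure we leave the level unchanged and stop. We also stop when the level falls below $R_*$. Until it stops, the chain describes the true dynamics.

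Let $R_k$ be the successive levels. Define a clock by $\vartheta_0=0$ and
$$\Delta\vartheta_k=\vartheta_{k+1}-\vartheta_k=\frac{\lceil R_k^{3/2}\rceil}{\mathsf nR_k}.$$
By (4.3), a successful block lasts a time $\Delta\vartheta_k(1+\mathcal O(R_k^{-1/5}))$, and $I$ changes by at most $R_k^{4/5}$ during it. Let $\mathbb E_k$ denote expectation given the first $k$ blocks. Proposition 5.1 becomes
$$\mathbb E_k\Delta R_k=\big(2D+\mathcal O(R_k^{-1/50})\big)\Delta\vartheta_k,\qquad \mathbb E_k(\Delta R_k)^2=\big(2D+\mathcal O(R_k^{-1/50})\big)R_k\Delta\vartheta_k. \tag{5.1}$$

**Lemma 5.2.** *Let $\gamma\in[\frac12,1)$, and let $R_*$ be large depending on $\gamma$. Start from a good pair of level $R$.*

(a) *For $R_*\le L\le R$, the probability that some block fails or that the level falls below $L$ is at most $(L/R)^\gamma$.*

(b) *For $L\ge R$, the expected clock value when the chain first reaches level $L$ or stops is $\mathcal O(L)$.*

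(c) *Almost surely, if the chain never stops, then the orbit satisfies the bounds of Theorem 2.2(b).*

(d) *As $R\to\infty$, uniformly over good pairs, $u\mapsto I(s_0+Ru)/R$ converges in law to the diffusion with generator $D(x\partial_x^2+2\partial_x)$ started at $1$.*

*Proof.* Taylor's formula and (5.1) give
$$\mathbb E_kR_{k+1}^{-\gamma}=R_k^{-\gamma}-\big(D\gamma(1-\gamma)+\mathcal O(R_k^{-1/50})\big)R_k^{-\gamma-1}\Delta\vartheta_k .$$
Since $D>0$, the decrease exceeds the probability of failure. So $R_k^{-\gamma}$ plus the indicator of failure is a positive supermartingale. This proves (a).

By (5.1), $D\Delta\vartheta_k\le\mathbb E_k\Delta R_k\le3D\Delta\vartheta_k$. The lower bound and optional stopping give (b). The upper bound shows that level $L$ is reached before the clock shows $\vartheta$ with probability $\mathcal O((R+\vartheta+\sqrt L)/L)$.

Apply these three estimates and the Borel–Cantelli lemma to $L=2^j$. If the chain never stops, then almost surely, for all large $j$, it first reaches $2^j$ at a clock value between $j^{-2}2^j$ and $j^22^j$, and afterwards it stays above $j^{-4}2^j$. Since the clock is comparable to the true time, (c) follows.

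In the scaling of (d) the jumps tend to zero, and by (a) so does the probability of stopping. By (5.1), the conditional mean and variance per unit time converge to $2D$ and $2Dx$, uniformly for $x$ in compact subsets of $(0,\infty)$. The limit diffusion is $D/2$ times a squared Bessel process of dimension four, so it neither explodes nor hits zero. The diffusion approximation theorem [EK, Theorem 7.4.1] gives (d). ∎

**Proof of Theorem 2.2(a).** It suffices to take $\gamma\ge\frac12$ and $R$ large. Let $\mathcal V$ be the volume of the initial conditions outside $\mathcal E$ with $R\le|v|\le2R$. During the time interval $[0,1]$ their speed stays comparable to $R$, and each undergoes at least $c_\#R$ collisions. The resulting states form a set of $m$-measure at least $c_\#R\mathcal V$, with $|s|\le2$ and $I$ comparable to $R$. By Remark 3.3 and Lemma 5.2(a),(c), this measure is at most $C_\gamma R^{3-\gamma}$. Hence $\mathcal V\le C_\gamma R^{2-\gamma}$. ∎

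**Proof of Theorems 2.2(b) and 2.3.** Take $\gamma=\frac12$. Split $\mathcal E$ according to the first collision after which $I$ stays above $2/\varepsilon_0$, and apply Remark 3.3. This reduces the problem to a measure $\psi\ell$, where $\psi\in L^1(\ell)$ is supported on orbits that escape and stay above $2/\varepsilon_0$.

By (3.6) and Fatou's lemma, $\liminf Z_n<\infty$ on almost all such orbits. So, for each large $R'$, the first time at which $\ell_n$ is good and has level at least $R'$ is almost surely finite. As $R'\to\infty$ this time tends to infinity, and the conditional expectation of $\psi$ at this time converges to $\psi$ in $L^1$. It therefore suffices to prove both statements for a good pair of level at least $R'$, up to an error in probability that tends to zero as $R'\to\infty$.

For Theorem 2.2(b) this is Lemma 5.2(a),(c). For Theorem 2.3, fix a small $\zeta>0$. By Lemma 5.2(a),(b), the chain reaches level $\zeta\Theta$ within time $\sqrt\zeta\,\Theta$, except with probability $\mathcal O(\sqrt{R_*/R'}+\sqrt\zeta)$. Until then $I\le2\zeta\Theta$. By Lemma 5.2(d), the subsequent rescaled motion converges, as $\Theta\to\infty$, to the diffusion started at $\zeta$. As $\zeta\to0$ this diffusion converges to $\frac D2|\mathbf B_u|^2$. ∎

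## 6. One block estimate: rapidly oscillating observables

By (4.4) we need the time averages of $G_1$ and $G_2$. We can control the dependence of $G_1$ on $s$ only on the scale $1/R$ of a single flight. So we must exclude a resonance between such oscillations and the collision times. The next estimate does this. It is proved in Appendix A.

**Proposition 6.1.** *Let $R^{-1/8}\le|\xi|\le R^{1/8}$ and $S_n=\sum_{k<n}S\circ T_s^k$. For every standard curve frozen at time $s$, every complex density $\rho$ of bounded variation on it, and every Lipschitz function $g(i,\alpha,p)$,*
$$\int\rho\,e^{\mathrm i\xi S_N}\,g\circ T_s^N\,d\alpha=\mathcal O(R^{-\infty})\,\|g\|\operatorname{Var}\rho .$$

For a function $b(i,\alpha,p,s)$ that is $1$-periodic in $s$, set
$$\langle b\rangle=\frac1{\mathsf n}\int_0^1\mu_s(b(\cdot,s))\,\frac{ds}{\bar\tau(s)} .$$

**Lemma 6.2.** *Let $b$ be bounded by $1$ and $1$-Lipschitz in $(\alpha,p,Rs)$. For an $R$-admissible pair,*
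$$\frac1M\sum_{n<M}\mathbb E(b\circ F^n)=\langle b\rangle+\mathcal O(K^2R^{-1/10}).$$

*Proof.* Choose a real Schwartz kernel whose Fourier transform has compact support and equals $1$ near zero. Let $b_+$ and $b_-$ be the convolutions of $b$ in $s$ with this kernel, rescaled to the widths $R^{-11/10}$ and $R^{-9/10}$ respectively.

*Large frequencies.* The Lipschitz bound gives $b-b_+=\mathcal O(R^{-1/10})$.

*Intermediate frequencies.* We have $b_+-b_-=\sum_jb_j(i,\alpha,p)e^{2\pi\mathrm ijs}$, where $c_\#R^{9/10}\le|j|\le C_\#R^{11/10}$ and $\|b_j\|=\mathcal O(1)$. Let $\ell'=(W,\rho)$ be an interior pair in $\{R/2\le I\le2R\}$, and let $(s_*,\varepsilon_*)$ be a value of $y$ on $W$. Match $\ell'$ for $N$ steps with its copy frozen at time $s_*$. By Proposition 3.4(c), (3.2) and (3.3), matched orbits end at distance $\mathcal O(N/R)$ in $(\alpha,p)$, and
$$s_N=s(\tilde\alpha_0)+\varepsilon_*w(s_*)S_N+\mathcal O(N^2/R^2),$$
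where $S_N$ is computed along the frozen orbit. Put $\xi_j=2\pi j\varepsilon_*w(s_*)$. Since $b_+-b_-$ is $\mathcal O(1)$-Lipschitz in $(\alpha,p,Rs)$,
$$\ell'\big((b_+-b_-)\circ F^N\big)=\sum_j\int\rho\,e^{2\pi\mathrm ijs(\alpha)}e^{\mathrm i\xi_jS_N}\,b_j\circ T_{s_*}^N\,d\alpha+\mathcal O(N^2R^{-1}\operatorname{Var}\rho).$$
By Proposition 6.1 the sum is $\mathcal O(R^{-\infty})\operatorname{Var}\rho$. Apply this to $\ell_{n-N}$ and use (3.6). We get $\mathbb E((b_+-b_-)\circ F^n)=\mathcal O(R^{-1/3})$ for $n\ge N+K$.

*Small frequencies.* The function $b_-$ has Lipschitz norm $\mathcal O(R^{9/10})$. The measure $\mu_s/\bar\tau(s)$ is Lipschitz in $s$ for the total variation norm, so $\langle b_-\rangle=\langle b\rangle+\mathcal O(R^{-9/10})$. Define $\Psi$ by $\Psi'=(\bar b_--\langle b_-\rangle)/\bar\tau$. It is periodic by the definition of $\langle\cdot\rangle$. The observable
$$g=b_--\langle b_-\rangle-\Psi'(s)\tau$$
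satisfies $\bar g=0$ and $\|g\|=\mathcal O(R^{9/10})$. Hence $\mathbb E(g\circ F^n)=\mathcal O(K^2R^{-1/10})$ for $n\ge K$, by Lemma 4.2. Finally, on the event (4.3),
$$(\Psi'\tau)\circ F^n=L\big(\Psi(s_{n+1})-\Psi(s_n)\big)+\mathcal O(R^{-1/10}).$$
The first term telescopes and contributes $\mathcal O(R/M)$ to the average. ∎

The functions $G_1$ and $G_2$ are far from Lipschitz, but their integrals along standard pairs behave well. Let $G$ be a function of the state, $1$-periodic in $s$. We call it *$\Lambda$-regular* if $|G|\le\Lambda R$ and if, for all standard pairs in $\{R/2\le I\le2R\}$,
$$|\ell(G)|\le\Lambda\big(\|\rho\|_1+R^{-1}\operatorname{Var}\rho\big), \tag{6.1}$$
$$|\ell(G)-\tilde\ell(G)|\le\Lambda(d+R\varsigma+R^{-1})\operatorname{Var}\rho\quad\text{when }\ell,\tilde\ell\text{ are }(d,\varsigma)\text{-close}. \tag{6.2}$$
Write $\langle G\rangle_L$ for the average $\langle\cdot\rangle$ of the restriction of $G$ to $I=L$. By Remark 3.3,
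$$\langle G\rangle_R=\mathcal O(\Lambda),\qquad |\langle G\rangle_L-\langle G\rangle_R|\le C_\#\Lambda\,(|L-R|+1)/R. \tag{6.3}$$

**Lemma 6.3.** *If $G$ is $\Lambda$-regular, then for an $R$-admissible pair of level $L$,*
$$\frac1M\sum_{n<M}\mathbb E(G\circ F^n)=\langle G\rangle_L+\mathcal O(\Lambda K^2R^{-1/20}).$$

*Proof.* Let $d=R^{-1/20}$. Let $b$ be the convolution of $G|_{I=L}$ with a smooth probability kernel of width $d$ in $(\alpha,p,Rs)$. It is defined for lines within $r/2$ of $O_i(s)$. Slice the kernel and its derivatives by lines of slope $C_1/2$ and apply (6.1). This gives $|b|\le C_\#\Lambda$ and $|\nabla b|\le C_\#\Lambda/d$. Multiplying by a Lipschitz cutoff, we extend $b$ to all lines without changing it within $r/4$ of $O_i(s)$.

Let $\ell'=(W,\rho)$ be an interior pair whose level is within $R^{4/5}$ of $L$. Replacing $\varepsilon$ by $1/L$ on $W$ gives a standard pair that is $(0,C_\#R^{-6/5})$-close to $\ell'$. The number $\ell'(b)$ is the average of the integrals of $G$ over the translates of this pair. By Remark 3.5, (6.1) and (6.2),
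$$|\ell'(G)-\ell'(b)|\le C_\#\Lambda d\operatorname{Var}\rho .$$
With (3.6) and (4.3), this gives $\mathbb E((G-b)\circ F^n)=\mathcal O(\Lambda d)$ for $K\le n<M$. With Remark 3.3, it gives $\langle b\rangle=\langle G\rangle_L+\mathcal O(\Lambda d)$. The first $K$ times contribute $\mathcal O(\Lambda KR/M)$. Now apply Lemma 6.2 to $c_\#d\,b/\Lambda$. ∎

## 7. One block estimate: variance and drift

**Lemma 7.1.** *The functions $G_1$ and $G_2$ are $C_\#K^3$-regular.*

*Proof.* We have $|G_2|\le C_\#K$, and Proposition 3.4 gives
$$|\ell(G_2)-\tilde\ell(G_2)|\le C_\#K(d+K^2\varsigma)\operatorname{Var}\rho. \tag{7.1}$$
This inequality also holds when one of the pairs is frozen.

For $G_1$, the bound (6.1) is Lemma 4.2. To prove (6.2), match the two pairs for $K/2$ steps. The unmatched families have mass $\mathcal O((d+K^2\varsigma)\operatorname{Var}\rho)$, and $K/2$ steps remain before $a$ is evaluated. So Lemma 4.2 applies to them and compensates the factor $R$ in $G_1$. They contribute at most
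$$C_\#K^2\big(d+K^2\varsigma+\mathcal O(R^{-\infty})\big)\operatorname{Var}\rho .$$
The matched pairs are $(x,x)$-close with $x=C_\#(K\varsigma+d/R)$. By (3.8) they contribute at most
$$C_\#RK^2x\operatorname{Var}\rho\le C_\#K^3(R\varsigma+d)\operatorname{Var}\rho .\qquad ∎$$

**Proof of Proposition 5.1.** By (7.1), Remark 3.3 and (4.1), the $\mu_s$-average of $G_2|_{I=L}$ is $\sigma^2(s)+\mathcal O(K^3/R)$. Hence $\langle G_2\rangle_L=\mathsf v+\mathcal O(K^3/R)$. Put $\mathsf b=\langle G_1\rangle_R$, so that $\mathsf b=\mathcal O(K^3)$. Combine (4.4), (6.3) and Lemmata 6.3 and 7.1. For every $R$-admissible pair of level $L$ we obtain
$$\begin{aligned}
\mathbb E(I_M-I_0)&=\frac MR\Big(\mathsf b+\mathcal O\big(R^{-1/21}+K^3|L-R|/R\big)\Big),\\
\mathbb E(I_M-I_0)^2&=M\big(\mathsf v+\mathcal O(R^{-1/21})\big).
\end{aligned} \tag{7.2}$$

It remains to identify $\mathsf b$. We use the invariance of $m$ on physical states, with $s$ taken modulo one. Let $\phi(I)$ vanish for $I\le2/\varepsilon_0$ and equal $1$ for large $I$. For the true collision map, the flux
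$$\mathcal J=\int(\phi\circ F-\phi)\,dm$$
is finite. It does not depend on $\phi$, because the difference of two such functions has compact support.

Let $H=R^{1-1/42}$ and $\phi(I)=\phi_0((I-R)/H)$, where $\phi_0$ is smooth and increases from $0$ to $1$ on $[-1,1]$. Let $\Omega=\{|I-R|\le2H\}$. We claim that
$$\int_\Omega\big(\phi(I_M)-\phi(I_0)\big)\,dm=M\mathcal J+\mathcal O(R^{-\infty}). \tag{7.3}$$
Indeed, by Remark 3.3 and (4.3), the cutoff affects a subset of $\Omega$ of measure $\mathcal O(R^{-\infty})$. Remove this subset. The left side of (7.3) is then $\sum_{n<M}\int_{F^n\Omega}(\phi\circ F-\phi)\,dm$. Suppose that a point in the support of $\phi\circ F-\phi$ does not lie in $F^n\Omega$. Then its backward orbit leaves $\Omega$ within $n$ steps. So it is the image of a state just outside $\Omega$ whose level changes by at least $H/2$ within $M$ steps. By (4.3) and the invariance of $m$, such points have measure $\mathcal O(R^{-\infty})$. This proves (7.3).

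We now evaluate the left side of (7.3) by Taylor's formula, using Remark 3.3 and (7.2). By (3.1), the marginal of $m$ in $I$ is a constant multiple of $I^2(1+\mathcal O(1/I))\,dI$. Dividing by $MR$ and by this constant, we get
$$\frac1R\int\Big(\frac{\mathsf b}R\phi'+\frac{\mathsf v}2\phi''\Big)I^2\,dI=\mathcal O\Big(\frac{K^3H}R+\frac{R^{1-1/21}}H+\frac{K^2R^{7/4}}{H^2}+\frac1R\Big).$$
The four errors come from the mean, the variance, the third order term and the flux. Their sum is $\mathcal O(K^3R^{-1/42})$. On the other hand,
$$\int\phi'I^2\,dI=R^2\big(1+\mathcal O(H/R)\big),\qquad \frac12\int\phi''I^2\,dI=-\int\phi'I\,dI=-R\big(1+\mathcal O(H/R)\big).$$
Hence $\mathsf b=\mathsf v+\mathcal O(K^3R^{-1/42})$. The proposition follows from (7.2) with $L=R$. ∎

## Appendix A. A Dolgopyat type estimate

The cancellation below goes back to [D1]. For billiard flows it comes from the contact structure, as in [C, BDL]. We give a direct proof because we need constants that are uniform in the table.

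**Proof of Proposition 6.1.** Write $T=T_s$ and assume $\|g\|\le1$. A *phase* on a frozen curve is a primitive $\Phi$ of $-P$. By (3.3), $dS=p\,d\alpha-p_1\,d\beta$. So $\Phi+S_n$ is a phase on each piece of the $n$-th image. For a standard pair with a phase, set
$$\Gamma_n(\ell,\Phi)=\int\rho\,e^{\mathrm i\xi(\Phi+S_n)}g\circ T^n\,d\alpha,\qquad \mathcal N_n=\sup_{\ell,\Phi}\frac{|\Gamma_n(\ell,\Phi)|}{\|\rho\|_1+R^{-1}\operatorname{Var}\rho}\le1 .$$
We claim that
$$\mathcal N_{n+2K}\le(1-c_\#R^{-1/4})\,\mathcal N_n+\mathcal O(R^{-\infty}). \tag{A.1}$$
This gives $\mathcal N_N=\mathcal O(R^{-\infty})$. The proposition follows by writing $\rho e^{-\mathrm i\xi\Phi}$ as a combination of four nonnegative densities.

To prove (A.1), normalize $\|\rho\|_1+R^{-1}\operatorname{Var}\rho=1$. After $K$ or more steps the variation is $\mathcal O(1)$. If $\|\rho\|_1\le\frac12$, then $|\Gamma_{n+2K}|\le(\frac12+C_\#/R)\mathcal N_n$. So we assume $\|\rho\|_1\ge\frac12$.

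*Step 1: choosing couples.* Consider $T^K_*\ell$ and a grid of small fixed mesh on the circle of directions. Replacing each density by its infimum on each grid interval loses a mass at most the mesh times the variation. So there are an index $i$ and a grid interval $J$ such that $T^K_*\ell$ contains a subfamily of mass $m_0\ge c_\#$, with index $i$ and constant densities on $J$.

Since $T^K$ is injective on the initial curve away from singularities, the curves of this subfamily do not cross. Order them increasingly and parametrize them by mass. The subfamily becomes $\int_0^{m_0}(W_x,|J|^{-1}\mathbf 1_J)\,dx$, with $P_x$ nondecreasing and piecewise constant in $x$.

Let $d=c_1/(1+|\xi|)$, where $c_1$ is a small constant. Couple $x$ with $x+d$ when $\lfloor x/d\rfloor$ is even. The integral in $x$ of $\int_J(P_{x+d}-P_x)$ is $\mathcal O(d)$ by telescoping. So, for a set of $x$ of measure at least $m_0/4$, the couple $P=P_x$, $\tilde P=P_{x+d}$ satisfies $\int_J(\tilde P-P)\le C_\#d$. The second derivatives are bounded, so interpolation gives
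$$\|\tilde P-P\|_\infty\le C_\#d^{2/3},\qquad \|\tilde P-P\|_{C^1}\le C_\#d^{1/3}. \tag{A.2}$$

Let $J_0$ be the middle third of $J$. The closed region between the two graphs over $J_0$ has $T^K_*\ell$-measure at least $d/3$. Apply Lemma 4.1 to a Lipschitz majorant of its indicator, supported in its $d^2$-neighborhood. This bounds the same measure by $C_\#(\text{area}+d^2)$. Hence, for $c_1$ small,
$$c_\#d\le\int_{J_0}(\tilde P-P)\le\int_J(\tilde P-P)\le C_\#d. \tag{A.3}$$

*Step 2: comparing phases.* Match each couple for $K$ steps by Proposition 3.4. By (A.2), all but a fraction $\mathcal O(d^{1/3})$ of its mass is matched. The matched pairs $\ell_j,\tilde\ell_j$ are $(C_\#\lambda^K,0)$-close. So their phases satisfy $\tilde\Phi_j-\Phi_j=\Delta_j+\mathcal O(\lambda^K)$ for a constant $\Delta_j$.

Consider two matched orbits ending at the same angle. By (3.3), $(\tilde\alpha_0,\dots,\tilde\alpha_{K-1})$ is a critical point of
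$$\tilde\Phi(\beta_0)+\sum_{k<K}S(\beta_k,\beta_{k+1}),\qquad \beta_K=\alpha_K .$$
The Hessian of this function is tridiagonal with bounded entries. By Proposition 3.4(c) and (A.2), $\sum_k|\alpha_k-\tilde\alpha_k|^2=\mathcal O(d^{4/3})$. Evaluating the function at $(\alpha_k)$ therefore gives
$$\Delta_j=(\tilde\Phi-\Phi)(\alpha_0)+\mathcal O(d^{4/3}).$$

Now $\tilde\Phi-\Phi$ is monotone. By (A.3), if $\ell_j$ comes from the left third of $J$ and $\ell_{j'}$ from the right third, then $c_\#d\le|\Delta_j-\Delta_{j'}|\le C_\#d$. Choose $c_1$ so that $C_\#|\xi|d\le1$. Then, for all the pieces coming from at least one of these two thirds, $\xi\Delta_j$ is at distance at least $c_\#|\xi|d$ from $2\pi\mathbb Z$. For these pieces
$$|1+e^{\mathrm i\xi\Delta_j}|\le2-c_\#R^{-1/4}.$$
Summed over all couples, their mass is at least $c_\#$.

*Step 3: cancellation.* Apply Proposition 3.4 to $\ell_j$ and $\tilde\ell_j$, with common density $\rho_j$. Along matched orbits the sums $S_n$ differ by $\mathcal O(\lambda^K)$, uniformly in $n$. Hence
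$$\Gamma_n(\ell_j,\Phi_j)+\Gamma_n(\tilde\ell_j,\tilde\Phi_j)=(1+e^{\mathrm i\xi\Delta_j})\,\Gamma_n(\ell_j,\Phi_j)+\mathcal O(R^{-\infty})\operatorname{Var}\rho_j .$$
We have decomposed $T^{2K}_*\ell$ into pairs of total mass at most one and total variation $\mathcal O(1)$. Bounding each term by the definition of $\mathcal N_n$, we obtain
$$|\Gamma_{n+2K}(\ell,\Phi)|\le(1-c_\#R^{-1/4}+C_\#R^{-1})\,\mathcal N_n+\mathcal O(R^{-\infty}),$$
which proves (A.1). ∎

## Appendix B. Positivity of the variance

Fix $s$ and write $T=T_s$. Let $\mathcal M$ be the set of frozen physical states, with coordinates $(i,\alpha,p)$. Suppose that $\sigma^2(s)=0$. By (4.1) the Birkhoff sums of $a$ are then bounded in $L^2$. Hence $a=f\circ T-f$ for some real $f\in L^2(\mu_s)$ of zero mean.

We use the following standard facts [CM, Chapters 4 and 5].

- Almost every point has local stable and unstable manifolds, and the two laminations are absolutely continuous. The points for which one of these manifolds does not extend to distance $u$ on both sides have measure $\mathcal O(u)$.
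- At a point where all iterates are smooth, every nonzero tangent vector grows exponentially either in the future or in the past.
- The singularities of the positive iterates lie on countably many $C^1$ stable curves, whose tangent vectors grow exponentially in the past. The symmetric statement holds for negative iterates, and the two singularity sets have countable intersection.

In our coordinates the invariant manifolds are graphs over $\alpha$ with bounded slopes. On unstable curves $\alpha$ is comparable to the usual arclength, and time reversal gives the size estimate for stable manifolds. For a flight from $q^-$ to $q^+$, the unstable slope is at least $-q^-\cdot\mathbf e(\alpha)$ and the stable slope is at most $-q^+\cdot\mathbf e(\alpha)$. Since $q^-$ is continuous on $\mathcal M$ and $|q^+-q^-|\ge10r$, nearby stable and unstable manifolds are uniformly transversal.

**Lemma B.1.** *The function $f$ agrees almost everywhere with a function that is Lipschitz on each component of $\mathcal M$.*

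*Proof.* By the ergodic theorem, $f$ is almost everywhere the Cesàro limit of $-\sum_{0\le k<n}a\circ T^k$, and also of $\sum_{0<k\le n}a\circ T^{-k}$. Since $a$ is a smooth function of two consecutive angles, $f$ is uniformly Lipschitz along stable and unstable manifolds, on a set of full measure. Join nearby points by one manifold of each kind. For almost every small vector $\mathbf u$ this gives
$$|f(x+\mathbf u)-f(x)|\le C_\#|\mathbf u|\quad\text{outside a set of measure }\mathcal O(|\mathbf u|). \tag{B.1}$$
Therefore $\psi=e^{\mathrm i\zeta f}$ has bounded variation in the interior of $\mathcal M$, for every $\zeta>0$.

Write the singular part of $\nabla\psi$, rotated by a right angle, as $X\nu$. Here $\nu$ is a finite measure and $X$ is a complex unit vector field. The map $T^n$ preserves area, and $\psi\circ T^n/\psi$ is smooth and unimodular wherever $T^n$ is smooth. So, for $n\in\mathbb Z$ and any Borel set $Y$ on which $T^n$ is smooth,
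$$\int_Y|dT^nX|\,d\nu=\nu(T^nY)\le\nu(\mathcal M).$$
By Fatou's lemma, $\nu$ gives no mass to the points at which all iterates are smooth.

Thus $\nu$ is carried by the singularity curves. On a $C^1$ curve, $\nu$ has no atoms and $X$ is tangent to the curve [AFP, Section 3.7]. So, at $\nu$-almost every point, the orbit is smooth in one time direction and $X$ grows exponentially in that direction. Fatou's lemma now gives $\nu=0$.

Hence $\psi\in W^{1,1}$, and (B.1) gives $|\nabla\psi|\le C_\#\zeta$. Letting $\zeta\to0$ proves the lemma. ∎

We conclude with the Fourier argument of Guillemin and Kazhdan [GK]. For its use with a reflecting boundary, see [IP].

**Proof of Proposition 2.1.** For a rigid translation, $a=w\,\dot{\mathbf c}\cdot(\mathbf e(\beta)-\mathbf e(\alpha))$ is a coboundary, so $D=0$.

Conversely, let $\sigma^2(s)=0$. Given $(q,\alpha)$, let $O_i+\mathbf m$ be the last scatterer met by the line through $q$ with direction $\alpha$, and let $x\in\mathcal M$ be the corresponding state. Define the $\mathbb Z^2$-periodic function
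$$U(q,\alpha)=w^{-1}\big(f(x)+\dot w\,(q-\mathbf m)\cdot\mathbf e(\alpha)\big).$$
Then $\mathbf e(\alpha)\cdot\nabla_qU=\dot w/w$, and by (3.3) $U$ jumps by $2\dot h\cos\varphi$ at each collision. This jump vanishes at grazing collisions. So $U$ is continuous across the surfaces where the last scatterer changes, and by Lemma B.1 it is Lipschitz.

Write $U=\sum_kU_k(q)e^{\mathrm ik\alpha}$ and $\mathbf e(\alpha)\cdot\nabla_q=e^{\mathrm i\alpha}\partial+e^{-\mathrm i\alpha}\bar\partial$. The transport equation reads
$$\partial U_k+\bar\partial U_{k+2}=0\quad(k\ge0),\qquad 2\operatorname{Re}\bar\partial U_1=\dot w/w .$$
At a boundary point with normal $n=\mathbf e(\theta)$, the function $U-\dot h\,\mathbf e(\alpha)\cdot n$ is invariant under $\alpha\mapsto2\theta+\pi-\alpha$. So, for $k\ge2$, the boundary values have the form $U_k=\mathrm i^ke^{-\mathrm ik\theta}u_k$ with $u_k$ real. The boundary of $Q_s$ runs clockwise around each scatterer. Stokes' formula therefore gives, in $L^2(Q_s)$,
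$$\|\bar\partial U_{k+2}\|^2-\|\bar\partial U_k\|^2=\|\partial U_k\|^2-\|\bar\partial U_k\|^2=\frac12\oint_{\partial Q_s}\operatorname{Im}(\bar U_k\,dU_k)=\frac k2\sum_i\int_0^{2\pi}u_k^2\,d\theta\ge0 .$$
Since $U$ is Lipschitz, $\|\nabla U_k\|\to0$ as $k\to\infty$. So all these terms vanish, and $U_k=0$ for $k\ge2$.

It follows that $\partial U_1=0$. Thus $\bar U_1$ is holomorphic on the connected complement of the scatterers in the plane, and its derivative has constant real part. So it is affine, and being periodic it is constant. Hence $U=U_0(q)+\mathbf u\cdot\mathbf e(\alpha)$ for a constant vector $\mathbf u$. The jump relation becomes $\dot h_i(\theta,s)=\mathbf u\cdot\mathbf e(\theta)$ for all $i$ and $\theta$.

If $D=0$, this holds for almost every $s$, and by continuity for every $s$. Integrating in $s$ shows that (A2) fails. ∎
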